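# Counting points of fixed degree in general position over function fields

Claude

*Autonomous unpublished manuscript*

## Introduction

By Northcott's theorem, a projective space has only finitely many algebraic points of given degree and bounded height. There is an obvious candidate for their asymptotic number: count the points over each field of the given degree by Schanuel's theorem, and add the main terms. For points of degree $d$ in $\mathbb P^{n-1}$, this candidate was confirmed over $\mathbb Q$ by Schmidt [Schm] when $d=2$ and $n\ge4$, and by Gao [G] when $n>d+1>3$. Widmer [W] confirmed it over every number field when $n$ exceeds roughly $5d/2$. In these results the dimension must grow with the degree. We show that over a function field dimension three suffices for every degree, provided the conjugates of the points counted are in general position.

Let $k$ be a global function field of characteristic $p$ with field of constants $\mathbb F_q$, and fix $d\ge3$. Let $\mathcal K$ be the set of separable extensions $K\subset\overline k$ of degree $d$ over $k$ with field of constants $\mathbb F_q$. Write $g_K$, $J_K$ and $\zeta_K$ for the genus, the class number and the zeta function of $K$, and $h_K$ for its relative height (recalled below). Set
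$$S_K(n)=\frac{J_K}{(q-1)\zeta_K(n)q^{n(g_K-1)}},\qquad S_k^{\rm sep}(n,d)=\sum_{K\in\mathcal K}S_K(n).\tag1$$

Thunder and Widmer [TW] proved that the sum of Schanuel constants converges when $n>d+2$, and that it gives the asymptotic number of points of degree $d$ when $n>2d+3$. Kettlestrings and Thunder [KT] settled the quadratic case. Thunder has since reached $n\ge d+2$ and found the order of magnitude for smaller $n$ (see the account in [BS, §1]).

When $n\le d$ the formula fails. It predicts about $q^{nm}$ points of relative height $m$, while a single line carries about $q^{(d+1)m}$. Manin's conjecture suggests that such excess should be confined to special configurations of conjugates, and this is what we prove.

Let $\mathcal C_n$ be the cone of forms of degree $d$ in $n$ variables that are *decomposable*, that is, products of linear forms over an algebraic closure. It is closed, geometrically irreducible and defined over $\mathbb F_p$. Its projectivization $\mathbb P(\mathcal C_n)$ parametrizes unordered $d$-tuples of points of $\mathbb P^{n-1}$, and agrees with $\operatorname{Sym}^d\mathbb P^{n-1}$ where the points are distinct. For $K\in\mathcal K$, the conjugates of $P=(x_1:\cdots:x_n)\in\mathbb P^{n-1}(K)$ are recorded by the norm form
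$$F_P=N_{K/k}(x_1X_1+\cdots+x_nX_n)\in\mathbb P(\mathcal C_n)(k).$$

**Definition.** For a Zariski open set $U\subseteq\mathbb P(\mathcal C_n)$ and an integer $m\ge0$, let $N_k(U,m)$ be the number of $P\in\mathbb P^{n-1}(\overline k)$ such that $K=k(P)$ lies in $\mathcal K$, $h_K(P)=m$ and $F_P\in U$.

**Theorem 1.** *Let $k$ be any global function field, $d\ge3$ and $n\ge4$. Then the series $S_k^{\rm sep}(n,d)$ converges. There is a non-empty open set $U_0\subseteq\mathbb P(\mathcal C_n)$, defined over $\mathbb F_p$, such that for every non-empty open $U\subseteq U_0$ and all $m\ge0$,*
$$N_k(U,m)=S_k^{\rm sep}(n,d)\,q^{nm}+O\big(q^{m(n-1/d)}\big).$$
*The implicit constant depends only on $k$, $n$, $d$ and $U$.*

The anticanonical height of $F_P$ on $\operatorname{Sym}^d\mathbb P^{n-1}$ is $q^{nm}$, and the rational points that do not arise from $\mathcal K$ form a thin set. Theorem 1 therefore proves the function field form of Manin's conjecture for singular Fano varieties ([BT], [Y, Conjecture 1.1]) for these symmetric powers. No condition is placed on $q$ or $p$.

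For $n=3$ an extra factor $m$ is expected, and it does occur in degree two [KT]. For $n=3$ we obtain the conjectured exponent (Theorem 2 below), but not an asymptotic formula.

Our proof gives no useful bound for the degree of the complement of $U_0$. For somewhat larger $n$ there is a simple explicit choice.

**Corollary 1.** *Suppose $n\ge4j+2$ and $d\le\binom{n-1+j}{j}$. In Theorem 1 one may take for $U_0$ the set of $d$-tuples of distinct points that impose independent conditions on forms of degree $j$. Such a $j$ exists whenever $n\ge4\lceil\log_5d\rceil+2$.*

It remains to recall the height. Let $K$ be $k$ or a member of $\mathcal K$. For non-zero $\mathbf x\in K^n$ put $\operatorname{div}(\mathbf x)=\sum_v\min_i\operatorname{ord}_v(x_i)\cdot v$ and $h_K(\mathbf x)=-\deg\operatorname{div}(\mathbf x)$. The height of a form is that of its coefficient vector, and Gauss's lemma gives $h_k(F_P)=h_K(P)$. We write $L(\mathfrak A)$ for the Riemann–Roch space of a divisor $\mathfrak A$.

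## Outline of the proof

Fields with $2g_K-1\le m$ can be treated one at a time by the Riemann–Roch theorem, once we know that there are not too many of them. The difficulty lies in bounding the number of fields, and in the points over fields of larger genus. We deduce both estimates from one theorem about the plane.

**Theorem 2.** *For every $\varepsilon>0$ there is a homogeneous polynomial $\Phi$ over $\mathbb F_p$, not identically zero on $\mathcal C_3$, such that*
$$\#\{F\in\mathbb P(\mathcal C_3)(k):\ h_k(F)=m,\ \Phi(F)\ne0\}\ll q^{m(3+\varepsilon)}.$$
*The polynomial and the implicit constant depend only on $k$, $d$ and $\varepsilon$.*

This is the Batyrev–Manin bound for the Hilbert scheme of $d$ points in the plane; for two points see Mânzăţeanu [M]. The exponent $3$ cannot be lowered, since a single field contributes $\gg q^{3m}$ forms for large $m$.

**Corollary 2.** *For every $\varepsilon>0$, the number of $K\in\mathcal K$ of genus $g$ is $\ll q^{g(2+\varepsilon)}$.*

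For $k=\mathbb F_q(T)$, with $q$ large and prime to $d!$, Landesman and Levy [LL] count $S_d$-extensions asymptotically by topological methods. We need an upper bound for all $k$ and $q$, and we do not use their work.

The reason for Theorem 2 is that a general decomposable ternary form is almost determined by its three diagonal coefficients. To make this precise, let $\mathbf G$ be a tuple of polynomials in $\mathbb F_q[X_1,\dots,X_r]$.

**Definition.** Let $\Omega\supseteq\mathbb F_q$ be a field. A point $x\in\Omega^r$ is *$\Delta$-rigid* if there is no non-constant $\gamma\in\overline\Omega[u]^r$ of degree at most $\Delta$ with $\gamma(0)=x$ and $\mathbf G(\gamma(u))=\mathbf G(x)$.

**Theorem 3.** *For every $\mathbf G$ and $\varepsilon>0$ there is a $\Delta$ with the following property. For every tuple $\mathbf a$ over $\mathbb F_q[T]$, the number of $\Delta$-rigid $f\in\mathbb F_q[T]^r$ with $\deg f\le m$ and $\mathbf G(f)=\mathbf a$ is $\ll q^{\varepsilon m}$. The implicit constant depends only on $q$, $\mathbf G$ and $\varepsilon$.*

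We prove this by applying the determinant method of Bombieri–Pila [BP] and Heath-Brown [HB] to $f$ together with many of its Hasse derivatives. Rigidity expresses high powers of the low derivatives as polynomials of small degree. The $j$th derivative then contributes a gain proportional to $1/j$, and the harmonic series diverges.

Several of these ideas have antecedents. The harmonic gain is familiar from the jet differentials of Green–Griffiths [GG] and Demailly [D]. Derivatives serve as extra interpolation variables in the decoding of Reed–Solomon codes [BCPZZ]. The filtration in Lemma 2 is of the kind used by Corvaja and Zannier [CZ]. Counting polynomials through the transcendence degree of their Hasse derivatives, as in Lemma 3, also appears in [BBCL]. Our proof that general decomposable forms are rigid is modelled on Mumford's theorem on zero-cycles [Mu], with $K_2$ in place of differential forms.

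We use the following estimates from [TW, Theorem 2 and Lemmas 2, 3]. Let $K\in\mathcal K$ have genus $g$, let $n\ge3$ and $m\ge0$, and let $N_K(n,m)$ be the number of $P\in\mathbb P^{n-1}(K)$ with $h_K(P)=m$. For every $\varepsilon>0$, with constants independent of $K$ and $m$,
$$N_K(n,m)=S_K(n)q^{nm}+O\big(q^{m(n+\varepsilon)/2}\big)\quad\text{if }m\ge2g-1,\tag2$$
$$N_K(n,m)\ll q^{m(n+1+\varepsilon)/2}\quad\text{if }m\le2g-2,\tag3$$
$$q^{g(1-\varepsilon)}\ll J_K\ll q^{g(1+\varepsilon)},\qquad1<\zeta_K(n)\ll1,\tag4$$
$$\#\{\text{effective divisors of $K$ of degree }m\}\ll q^{m(1+\varepsilon)}.\tag5$$
Also, $\mathcal K$ contains only finitely many fields of each genus [TW, Lemma 10].

## Proof of Theorem 3

In this section $k_0=\mathbb F_q(T)$, and $\delta\ge2$ is a bound for the degrees of the components of $\mathbf G$. We prove the estimate with $(4r+1)\varepsilon$ in place of $\varepsilon$, which suffices. Choose integers
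$$A>\frac{4(r+1)}{\varepsilon},\qquad\Lambda=8\delta(A+1)(100A)^r,\qquad\nu_0\ge\frac{r+2\Lambda}{\varepsilon},\tag6$$
and put $\Delta=q^{\nu_0}$ and $s=\delta\Delta$. "Rigid" will mean $\Delta$-rigid. The word "bounded" and all implicit constants refer only to $q$, $\mathbf G$ and $\varepsilon$.

Introduce variables $\mathbf Y_j=(Y_{1j},\dots,Y_{rj})$ of weight $j$, for $1\le j\le s$, and write
$$\mathbf G\Big(\mathbf X+\sum_{j=1}^s\mathbf Y_ju^j\Big)=\mathbf G(\mathbf X)+\sum_{j\ge1}\mathbf G^{[j]}(\mathbf X,\mathbf Y)u^j.$$
The components of $\mathbf G^{[j]}$ have total degree at most $\delta$ and are homogeneous of weight $j$ in $\mathbf Y$.

For a tuple $f$ of polynomials write $f(T+u)=\sum_jf^{[j]}u^j$, and put $\xi_f=(f,f^{[1]},\dots,f^{[s]})$. If $\mathbf G(f)=\mathbf a$, then
$$\mathbf G^{[j]}(\xi_f)=\mathbf a^{[j]}\qquad(1\le j\le s).\tag7$$
Call a proper ideal $\mathfrak a$ of $k_0[\mathbf X,\mathbf Y]$ *admissible* if every component of $\mathbf G^{[1]},\dots,\mathbf G^{[s]}$ is congruent modulo $\mathfrak a$ to an element of $k_0$.

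**Lemma 1.** *Rigidity is an open condition. Moreover, there is a bounded integer $w_0\ge1$ with the following property. Let $\mathfrak a$ be admissible, $E\supseteq k_0$ a field, $x\in E^r$ rigid and $\ell\ge1$. Put*
$$B=E[\mathbf X]/(\mathbf X-x)^\ell,\qquad R=B[\mathbf Y]/\mathfrak aB[\mathbf Y].$$
*Then each monomial of weight $w$ in $\mathbf Y$ is equal in $R$ to a polynomial over $B$ of degree at most $w_0+w/\Delta$.*

*Proof.* Let $\mathcal A=\bigoplus_w\mathcal A_w$ be the quotient of $\mathbb F_q[\mathbf X][\mathbf Y]$ by the components of $\mathbf G^{[1]},\dots,\mathbf G^{[s]}$ and the $Y_{ij}$ with $j>\Delta$, graded by weight. If $\deg\gamma\le\Delta$, then $\deg\mathbf G(\gamma)\le s$. So $x$ is rigid exactly when these relations, specialized at $x$, have only the zero $\mathbf Y=0$.

Let $O_w\subseteq\operatorname{Spec}\mathbb F_q[\mathbf X]$ be the open set on which the finite modules $\mathcal A_w,\dots,\mathcal A_{w+s-1}$ vanish. All $\mathcal A_{w'}$ with $w'\ge w$ vanish there. Hence the $O_w$ increase, and they stabilize at some $w_0\ge1$. By the Nullstellensatz and Nakayama's lemma, the rigid points are those lying over $O_{w_0}$. In particular $\mathcal A_w\otimes B=0$ for $w\ge w_0$.

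Now use induction on $w$, the case $w<w_0$ being trivial. For $w\ge w_0$, the monomial is a combination in $B[\mathbf Y]$ of the defining relations of $\mathcal A$, where a relation of weight $j$ has a coefficient of weight $w-j$. Apply the induction hypothesis to these coefficients. A component of $\mathbf G^{[j]}$ is constant in $R$, so it adds nothing to the degree. A variable $Y_{ij}$ with $j>\Delta$ adds $1$, and $1+(w-j)/\Delta\le w/\Delta$. ∎

Let $V(D)$ be the span of the monomials of degree less than $D$ in each $X_i$ and of total degree at most $D$ in $\mathbf Y$. For admissible $\mathfrak a$, let $H(D)$ be the dimension of the image of $V(D)$ in $k_0[\mathbf X,\mathbf Y]/\mathfrak a$. Then $1\le H(D)\le(2D)^{r(s+1)}$.

Put $D'=D+\lceil D/s\rceil$. For $D\ge s$ we have $(D'/D)^{r(s+1)}\le(1+2/s)^{r(s+1)}<55^r$. Iterating $D\mapsto D'$, we find a bounded $D_1$ such that for every admissible $\mathfrak a$ some integer $D$ satisfies
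$$2\delta sw_0\le D\le D_1,\qquad H(D')\le100^rH(D).\tag8$$
Given $\mathfrak a$, we always take the least such $D$, and we write $H=H(D)$ and $\ell=AD$.

Let $\xi=(x,y)$ be a point over a field $\Omega\supseteq k_0$, with maximal ideal $\mathfrak m_\xi$. Let $\rho(\xi)$ be the dimension of the $\Omega$-span of $V(D)$ in $\Omega[\mathbf X,\mathbf Y]/(\mathfrak a,\mathfrak m_\xi^\ell)$. We call $\xi$ *exceptional for $\mathfrak a$* if $x$ is rigid and $\rho(\xi)>H/2$.

The next lemma is the heart of the proof. Note that its bound $\Lambda$ was chosen before $\Delta$.

**Lemma 2.** *Suppose $\xi=(x,y)$ is exceptional, and the $y_{ij}$ with $(i,j)\in\mathcal I$ are algebraically independent over $k_0(x)$. Then $\sum_{(i,j)\in\mathcal I}1/j\le\Lambda$.*

*Proof.* We may assume $\mathcal I$ is non-empty. Take $E=k_0(x)$, with $B$ and $R$ as in Lemma 1. Put $E'=E(y_\alpha:\alpha\in\mathcal I)$ and $R'=R\otimes_EE'$. Let $M$ and $M'$ be the $E'$-spans in $R'$ of the polynomials over $B$ of degree at most $D$ and $D'$ respectively.

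The ring $B$ is spanned by monomials with all exponents less than $AD$. Each of these is the product of a monomial with exponents less than $D$ and one of $A^r$ fixed monomials. By (8),
$$\dim M'\le A^rH(D')\le(100A)^rH.\tag9$$

For $\alpha=(i,j)\in\mathcal I$ put $z_\alpha=Y_\alpha-y_\alpha$ and $\mu_\alpha=\lfloor D/(2\delta j)\rfloor$. By (8) we have $D/(4\delta j)\le\mu_\alpha\le D$. By Lemma 1, each $Y_\alpha^\mu$ with $\mu\le\mu_\alpha$ equals in $R$ a polynomial of degree at most $w_0+D/(2s)\le D/s$. Therefore
$$z_\alpha^{\mu_\alpha}M\subseteq M'.\tag{10}$$

Order the exponent vectors $\beta\in\mathbb Z_{\ge0}^{\mathcal I}$ by their sum $|\beta|$, and then lexicographically. Let $\mathfrak j_\beta$ and $\mathfrak j_\beta^+$ be the ideals of $R'$ generated by the $z^{\beta'}$ with $\beta'\ge\beta$ and with $\beta'>\beta$ respectively. Multiplication by $z^\eta$ gives an isomorphism
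$$\mathfrak j_\beta/\mathfrak j_\beta^+\longrightarrow\mathfrak j_{\beta+\eta}/\mathfrak j_{\beta+\eta}^+.$$
Indeed, this is clear for the corresponding ideals in the polynomial ring $R\otimes_EE[y_\alpha:\alpha\in\mathcal I]=R[z_\alpha:\alpha\in\mathcal I]$, and $R'$ is a localization of that ring.

Let $c(\beta)=\dim\,(M\cap\mathfrak j_\beta)/(M\cap\mathfrak j_\beta^+)$, and define $c'(\beta)$ in the same way from $M'$. The isomorphism and (10) give
$$c(\beta)\le c'(\beta+\mu_\alpha\mathbf e_\alpha),$$
where $\mathbf e_\alpha$ is a unit vector.

The image of $M$ in $R'/(z)^\ell$ has dimension $\sum_{|\beta|<\ell}c(\beta)$. This is at least $\rho(\xi)$, because $(\mathbf X-x)^\ell$ and $(z)^\ell$ both lie in $\mathfrak m_\xi^\ell$. Consequently
$$\rho(\xi)\sum_\alpha\mu_\alpha\le\sum_\alpha\mu_\alpha\sum_{|\beta|<\ell}c'(\beta+\mu_\alpha\mathbf e_\alpha)\le\sum_{|\beta|<\ell+D}c'(\beta)\sum_{\alpha:\,\mu_\alpha\le\beta_\alpha}\mu_\alpha\le(\ell+D)\dim M'.$$
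With (9) this gives
$$\frac H2\cdot\frac D{4\delta}\sum_{(i,j)\in\mathcal I}\frac1j\le(A+1)D(100A)^rH,$$
which is the assertion. ∎

Put $D_2=(r+1)D_1$. This bounds $\delta$ and the total degrees of the monomials in $V(D)$.

**Lemma 3.** *Let $\mathfrak a$ be admissible and generated in degrees at most $D_2$. The number of $f\in\mathbb F_q[T]^r$ with $\deg f\le m$ and $\xi_f$ exceptional for $\mathfrak a$ is $\ll q^{\varepsilon m}$, uniformly in $\mathfrak a$.*

*Proof.* Choose linearly independent generators of degree at most $D_2$, and multiply them by all monomials of degree less than $\ell$. The Taylor coefficients of order less than $\ell$ at $\xi$ of these products form a matrix. Adjoining the Taylor coefficients of the monomials in $V(D)$ raises its rank by exactly $\rho(\xi)$.

Both matrices have bounded size, and their entries are polynomials of bounded degree in $\xi$. Since rigidity is open, the exceptional points form a bounded union of open subsets of closed sets defined by equations of bounded degree. By Bézout's inequality, they lie in a bounded number of irreducible varieties over $\overline{k_0}$ of bounded degree, each with an exceptional generic point.

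Let $Z$ be one of these varieties, with generic point $(x,y)$. Choose a transcendence basis of $k_0(x,y)$ over $k_0(x)$ greedily from the $y_{ij}$, in order of increasing $j$. Let $t(Q)$ be the number of its members with $j<Q$. Since $\sum_{q^\nu>j}q^{-\nu}\le2/j$, Lemma 2 gives
$$\sum_{\nu=1}^{\nu_0}\frac{r+t(q^\nu)}{q^\nu}\le r+2\Lambda.$$
By (6), some $Q=q^\nu\le\Delta$ has $r+t(Q)\le\varepsilon Q$. The closure of the projection of $Z$ to the coordinates $\mathbf X,\mathbf Y_1,\dots,\mathbf Y_{Q-1}$ thus has dimension at most $\varepsilon Q$ and bounded degree.

Let $\Gamma$ be the set of elements of $\mathbb F_q[T^Q]$ of degree at most $m$ in $T$, so that $|\Gamma|\le q^{m/Q+1}$. Write $f=\sum_{i<Q}T^i\phi_i$ with $\phi_i\in\Gamma^r$. Since $\phi_i(T+u)\equiv\phi_i(T)\pmod{u^Q}$,
$$f^{[j]}=\sum_{j\le i<Q}\binom ijT^{i-j}\phi_i\qquad(0\le j<Q).$$
This is an invertible linear change of coordinates. So if $\xi_f\in Z$, the point $(\phi_i)\in\Gamma^{rQ}$ lies on a fixed variety of bounded degree and of dimension at most $\varepsilon Q$.

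A variety $Z'$ has at most $\deg(Z')|\Gamma|^{\dim Z'}$ points with all coordinates in $\Gamma$, as one sees by slicing with coordinate hyperplanes. The lemma follows. ∎

Now fix $\mathbf a$ and $m\ge1$. Let $\Sigma$ be the set counted in Theorem 3, which we may assume non-empty. For non-empty $\Sigma'\subseteq\Sigma$, let $I(\Sigma')$ be the space of polynomials over $k_0$ of degree at most $D_2$ that vanish at $\xi_f$ for all $f\in\Sigma'$.

By (7), $I(\Sigma')$ generates an admissible ideal. For this ideal, $H$ is the rank of the matrix of values of the monomials in $V(D)$ at these points $\xi_f$.

**Lemma 4.** *Let $I=I(\Sigma')$, and let $f\in\Sigma'$ be such that $\xi_f$ is not exceptional for the ideal $(I)$. There is a non-zero $\Theta=\Theta(I,f)\in\mathbb F_q[T]$ of degree $\ll m$ with the following property. Let $\pi\nmid\Theta$ be irreducible, and let $f_1,\dots,f_H\in\Sigma$ be congruent to $f$ modulo $\pi^{2s}$, with $I$ vanishing at each $\xi_{f_j}$. Then for any monomials $\psi_1,\dots,\psi_H\in V(D)$,*
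$$\operatorname{ord}_\pi\det\big(\psi_i(\xi_{f_j})\big)\ge s\ell H/2.$$

*Proof.* The space $I$ is the kernel of a matrix with boundedly many columns and entries of degree $\ll m$. By Cramer's rule, it has a basis $(b_\nu)$ whose coefficients lie in $\mathbb F_q[T]$ and have degree $\ll m$.

Choose monomials $\chi_1,\dots,\chi_\rho$, with $\rho\le H/2$, that span $V(D)$ modulo $(I)+\mathfrak m_{\xi_f}^\ell$. Each monomial $\psi\in V(D)$ can be written as
$$\psi=\sum_ic_i\chi_i+\sum_\nu p_\nu b_\nu+\psi^*,\qquad c_i\in k_0,\quad\deg p_\nu<\ell,\quad\psi^*\in\mathfrak m_{\xi_f}^\ell.$$
The condition on $\psi^*$ is a linear system for the $c_i$ and the coefficients of the $p_\nu$. It has bounded size and entries of degree $\ll m$. We may therefore solve all these systems with a common denominator $\Theta$ of degree $\ll m$.

If $\pi\nmid\Theta$, then $\psi^*$ has $\pi$-integral coefficients, and so does its Taylor expansion at $\xi_f$. By the Leibniz rule, $\xi_{f_j}\equiv\xi_f\pmod{\pi^s}$. Hence
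$$\psi(\xi_{f_j})\equiv\sum_ic_i\chi_i(\xi_{f_j})\pmod{\pi^{s\ell}}.$$
Our matrix is thus congruent modulo $\pi^{s\ell}$ to a $\pi$-integral matrix of rank at most $\rho$. Its determinant has order at least $s\ell(H-\rho)$. ∎

When $\xi_f$ is exceptional we put $\Theta(I,f)=1$. One obstacle remains: imposing a congruence modulo $\pi$ may change $I$, and with it $\Theta$. We get around this by using many random moduli, so that any one of them seldom matters.

*Proof of Theorem 3.* We may assume $m$ is large. Let $b$ be the dimension of the space of polynomials in $\mathbf X,\mathbf Y$ of degree at most $D_2$. Put $t_0=10b$ and $\lambda=\lceil\varepsilon m/(st_0)\rceil$.

Choose $f\in\Sigma$ and monic irreducibles $\pi_1,\dots,\pi_{2t_0}$ of degree $\lambda$, independently and uniformly at random. For a set $W$ of indices put
$$\Sigma_W=\{f'\in\Sigma:\ f'\equiv f\bmod\pi_i^{2s}\text{ for all }i\in W\},\qquad I_W=I(\Sigma_W).$$
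The spaces $I_{\{1,\dots,t\}}$ increase with $t$, and they increase strictly at most $b$ times. So there is a $t$ with $t_0<t\le2t_0$ for which $I_{\{1,\dots,t-1\}}\ne I_{\{1,\dots,t\}}$ has probability at most $1/10$. Fix this $t$, and let $W=\{1,\dots,t\}$.

Call $i\in W$ *good* if
$$I_{W\setminus\{i\}}=I_W\qquad\text{and}\qquad\pi_i\nmid\Theta(I_{W\setminus\{i\}},f)\prod_{i'\in W\setminus\{i\}}\pi_{i'}.$$
By symmetry, the first condition fails with probability at most $1/10$. The polynomial on the right of the second condition has degree $\ll m$ and is independent of $\pi_i$. There are $\gg q^\lambda/\lambda$ choices for $\pi_i$, so that condition fails with probability $\ll mq^{-\lambda}$.

For large $m$, each index is therefore good with probability at least $7/8$. By Markov's inequality, with probability at least $3/4$ at least half of the indices are good.

We claim that in this event $\xi_f$ is exceptional for $(I_W)$. Suppose not, and choose $H$ elements of $\Sigma_W$ and $H$ monomials in $V(D)$ with non-zero determinant. This determinant has degree at most $(r+1)DHm$. Lemma 4 applies at every good index, so the degree is at least
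$$\frac{t_0}2\cdot\lambda\cdot\frac{sADH}2\ge\frac{\varepsilon A}4\,DHm.$$
This contradicts (6) and proves the claim.

On the other hand, any fixed $\pi_1,\dots,\pi_t$ divide $\Sigma$ into at most $q^{2srt\lambda}\ll q^{4r\varepsilon m}$ congruence classes. By Lemma 3, each class has $\ll q^{\varepsilon m}$ elements that are exceptional for its own ideal. Hence $\frac34|\Sigma|\ll q^{(4r+1)\varepsilon m}$. ∎

## Proof of Theorem 2 and its Corollary

The *diagonal coefficients* of a ternary form of degree $d$ are those of $X_1^d$, $X_2^d$ and $X_3^d$. Consider the non-constant polynomial maps $u\mapsto F_u\in\mathcal C_3$ of degree at most $\Delta$ whose diagonal coefficients are constant. Let $Z_\Delta$ be the set of their initial values $F_0$. It is a constructible cone defined over $\mathbb F_p$.

**Lemma 5.** *For every $\Delta$, the set $Z_\Delta$ is not dense in $\mathcal C_3$.*

*Proof.* Otherwise $Z_\Delta$ contains the generic point. There is then such a map $F_u$ over an algebraically closed field $\Omega$ with
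$$F_0=c\prod_{i=1}^d(X_1+a_iX_2+b_iX_3),$$
where $c$ and the $a_i,b_i$ are algebraically independent over $\mathbb F_p$. Over a finite normal extension $E$ of $\Omega(u)$ we may write
$$F_u=c\prod_{i=1}^d(X_1+x_iX_2+y_iX_3).$$
The $-x_i$ are the roots of the monic polynomial $F_u(X,1,0)/c\in\Omega[u][X]$, whose constant term lies in $\Omega^\times$. So the $x_i$, and likewise the $y_i$, are units at all places of $E/\Omega$ not above $u=\infty$. After renumbering, $(x_i,y_i)$ reduces to $(a_i,b_i)$ at some place above $u=0$.

We use four standard facts about Milnor's $K_2$ (see [GS, Chapter 7]).

1. The norm $K_2(E)\to K_2(\Omega(u))$ is compatible with tame symbols.
2. An element of $K_2(\Omega(u))$ with trivial tame symbols at all finite places comes from $K_2(\Omega)$.
3. If $\sigma\in K_2(E)$ is fixed by $\operatorname{Aut}(E/\Omega(u))$, its norm has image $[E:\Omega(u)]\sigma$ in $K_2(E)$.
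4. At each place there is a homomorphism $K_2(E)\to K_2(\Omega)$ that takes a symbol of units to the symbol of their residues.

Apply these to $\sigma=\sum_i\{x_i,y_i\}$. By the first three, $[E:\Omega(u)]\sigma$ comes from $K_2(\Omega)$. Specializing above $u=0$ then shows that
$$\sum_i\{x_i,y_i\}-\sum_i\{a_i,b_i\}\quad\text{is torsion in }K_2(E).\tag{11}$$

Since $F_u$ is not constant, some $z$ among the $x_i,y_i$ is transcendental over $\Omega$. Choose a monomial valuation $v$ on $\mathbb F_p(a_1,b_1,\dots,a_d,b_d,z)$ under which these $2d+1$ elements have real values linearly independent over $\mathbb Q$. Extend it to a real valuation of $E$.

If $x+y=1$ with $xy\ne0$, then $v(x)=0$, $v(y)=0$ or $v(x)=v(y)$. So $\{x,y\}\mapsto v(x)\wedge v(y)$ defines a homomorphism $K_2(E)\to\bigwedge^2_{\mathbb Q}\mathbb R$, and (11) gives
$$\sum_iv(x_i)\wedge v(y_i)=\sum_iv(a_i)\wedge v(b_i).$$
Raise both sides to the $d$th power in the exterior algebra and multiply by $v(z)$. The left side becomes zero and the right side does not, a contradiction. ∎

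*Proof of Theorem 2.* Choose $T\in k$ with $k/\mathbb F_q(T)$ finite and separable, of degree $e$ say. Let $\omega_1,\dots,\omega_e$ be a basis of the integral closure of $\mathbb F_q[T]$ in $k$, and let $\mathfrak D$ be the divisor of poles of $T$.

Let $F$ be decomposable with $h_k(F)=m$, and put $l=\lceil(m+g_k)/e\rceil$. The divisor $l\mathfrak D+\operatorname{div}(F)$ has degree at least $g_k$. By the Riemann–Roch theorem we may scale $F$ so that its coefficients lie in $L(l\mathfrak D)$. Their coordinates in the basis $(\omega_i)$ are then polynomials of degree at most $l+O(1)$, as one sees by taking traces against the dual basis. Let $f$ be the tuple consisting of $T$ followed by all these coordinates.

For a homogeneous polynomial $\Psi$ of positive degree over $\mathbb F_p$, the multiplication table of the $\omega_i$ gives an identity $\Psi(F)=\sum_i\Psi_i(f)\omega_i$, where the $\Psi_i$ are polynomials over $\mathbb F_q$. Let $\Psi$ run through a finite set of defining equations of $\mathcal C_3$ and the three diagonal coefficients. Let $\mathbf G$ consist of the first coordinate and all the resulting $\Psi_i$.

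Then $\mathbf G(f)$ takes $\ll q^{3el}\ll q^{3m}$ values. By Theorem 3 there is a $\Delta$ such that $\ll q^{m(3+\varepsilon)}$ of our tuples $f$ are $\Delta$-rigid.

By Lemma 5 there is a homogeneous $\Phi$ over $\mathbb F_p$ that vanishes on $Z_\Delta$ but not on $\mathcal C_3$. It remains to show that $\Phi(F)=0$ whenever $f$ is not $\Delta$-rigid.

Let $\gamma$ be a non-constant curve through $f$ as in the definition of rigidity. Its first coordinate is constantly $T$. For each embedding $\tau:k\to\overline k$ over $\mathbb F_q(T)$, combine its other coordinates with the $\tau(\omega_i)$ to obtain a family of forms $F_u^\tau$. This family lies in $\mathcal C_3$, has constant diagonal coefficients, and starts at $\tau(F)$.

The matrix $(\tau(\omega_i))$ is invertible, so one of these families is not constant. For that $\tau$ we have $\tau(F)\in Z_\Delta$, and so $\tau(\Phi(F))=\Phi(\tau(F))=0$. ∎

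After multiplying $\Phi$ by a further polynomial, we may and do assume that it vanishes on all forms in $\mathcal C_3$ with a repeated factor. Then $\Phi(F_P)\ne0$ forces a point $P\in\mathbb P^2(K)$ to generate $K$.

We next show, uniformly in the field, that a closed condition removes few points when the height is large compared with the genus. Fix a divisor $\mathfrak A_0$ of $k$ of degree $1$. For a divisor $\mathfrak A$ of $k$, write $\mathfrak A_K$ for its conorm in $K\in\mathcal K$, which has degree $d\deg\mathfrak A$.

**Lemma 6.** *Let $\Psi$ be a homogeneous polynomial over $\overline k$ that is not identically zero on $\mathcal C_n$. Let $K\in\mathcal K$ have genus $g$, and let $m\ge2g-1$. The number of $P\in\mathbb P^{n-1}(K)$ with $h_K(P)=m$ and $\Psi(F_P)=0$ is*
$$\ll J_K\,q^{n(m-g)-(m-2g)/d},$$
*where the implicit constant depends only on $k$, $n$, $d$ and $\deg\Psi$.*

*Proof.* Each such $P$ has a representative $\mathbf x\in L(\mathfrak B)^n$, where $\mathfrak B$ is one of $J_K$ representatives of the divisor classes of degree $m$. Each space $L(\mathfrak B)^n$ has $q^{n(m+1-g)}$ elements.

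Fix a place $v$ of $k$, with local ring $\mathcal O_v$. Put $l=\lfloor(m-2g)/d\rfloor-\deg v$ and $\mathfrak B'=\mathfrak B-(l\mathfrak A_0)_K$. Since $\deg(\mathfrak B'-v_K)\ge2g$, the quotient $L(\mathfrak B')/L(\mathfrak B'-v_K)$ has dimension $d\deg v$. It is therefore the full reduction modulo $v$ of the $\mathcal O_v$-lattice in $K$ defined by $\mathfrak B'$. By Nakayama's lemma, $L(\mathfrak B')$ contains a basis $\theta_1,\dots,\theta_d$ of $K/k$.

Thus $L(\mathfrak B)^n$ contains the subgroup $\big(\bigoplus_i\theta_iL(l\mathfrak A_0)\big)^n$. On any coset of this subgroup, $\Psi\big(N_{K/k}(\mathbf x\cdot\mathbf X)\big)$ is a polynomial of degree at most $d\deg\Psi$ in $nd$ variables, each ranging over $L(l\mathfrak A_0)$.

This polynomial is non-zero. Indeed, $K/k$ is separable, so the $nd$ coefficients of the conjugate linear forms arise from these variables by an invertible affine substitution. By the Schwartz–Zippel lemma, the proportion of zeros is at most
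$$\frac{d\deg\Psi}{|L(l\mathfrak A_0)|}\le d\deg\Psi\cdot q^{g_k-1-l}\ll q^{-(m-2g)/d}.\qquad∎$$

*Proof of Corollary 2.* We may assume $g$ is large. Take $n=3$ and $m=3g$, and let $\Phi$ be as above. By (1), (2), (4) and Lemma 6, each $K\in\mathcal K$ of genus $g$ has
$$\gg J_Kq^{6g}\gg q^{g(7-\varepsilon)}$$
points $P\in\mathbb P^2(K)$ with $h_K(P)=3g$ and $\Phi(F_P)\ne0$. These points generate $K$, and each form comes from at most $d$ of them. By Theorem 2 there are $\ll q^{g(9+3\varepsilon)}$ such points over all the fields together. So there are $\ll q^{g(2+4\varepsilon)}$ fields, and $\varepsilon$ was arbitrary. ∎

## Proof of Theorem 1

Take $\varepsilon=1/12$. By (1), (4) and Corollary 2,
$$\sum_{K\in\mathcal K,\ g_K=g}S_K(n)\ll q^{g(3+2\varepsilon-n)}.\tag{12}$$
Thus $S_k^{\rm sep}(n,d)$ converges for $n\ge4$. We first deal with the fields of small genus, for which the choice of open set hardly matters.

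**Lemma 7.** *Let $n\ge4$, and let $U\subseteq\mathbb P(\mathcal C_n)$ be a non-empty open set of forms without repeated factors. The fields with $2g_K-1\le m$ contribute*
$$S_k^{\rm sep}(n,d)q^{nm}+O\big(q^{m(n-1/d)}\big)$$
*to $N_k(U,m)$.*

*Proof.* A point $P\in\mathbb P^{n-1}(K)$ with $F_P\in U$ generates $K$. Apply Lemma 6 to a polynomial $\Psi$ that vanishes on the complement of $U$. Together with (2) and (4), it shows that a field $K$ of genus $g\le(m+1)/2$ contributes
$$S_K(n)q^{nm}+O\big(q^{m(n+\varepsilon)/2}\big)+O\big(q^{m(n-1/d)}q^{g(1+\varepsilon-n+2/d)}\big).$$

We sum over these fields using Corollary 2. The first error term sums to $O(q^{m(n/2+1+\varepsilon)})$. The second sums to $O(q^{m(n-1/d)})$, because $3+2\varepsilon-n+2/d\le-1/6$. By (12), extending the sum of main terms to all of $\mathcal K$ costs $O(q^{m((n+3)/2+\varepsilon)})$. The lemma follows, since
$$\frac{n+3}2+\varepsilon\le n-\frac5{12}<n-\frac1d.\tag{13}$$
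∎

*Proof of Theorem 1.* Let $\Phi$ be given by Theorem 2 for $\varepsilon=1/12$, vanishing as before on forms with a repeated factor. Put
$$U_0=\big\{F\in\mathbb P(\mathcal C_n):\ \Phi\big(F(X_1,X_2,X_3,0,\dots,0)\big)\ne0\big\}.$$
By Lemma 7, it suffices to bound the number of points $P=(x_1:\cdots:x_n)$ counted by $N_k(U_0,m)$ whose field $K$ satisfies $m\le2g_K-2$.

For such a point, $P'=(x_1:x_2:x_3)$ is defined and satisfies $\Phi(F_{P'})\ne0$. Hence $P'$ generates $K$. Its height is some $m'\le m$, and by Theorem 2 there are $\ll q^{m'(3+\varepsilon)}$ possibilities for $P'$ of that height.

Fix $P'$ and a representative $\mathbf x'\in K^3$, and scale $\mathbf x$ to begin with $\mathbf x'$. The divisor $\operatorname{div}(\mathbf x')-\operatorname{div}(\mathbf x)$ is effective of degree $m-m'$. By (5) there are $\ll q^{(m-m')(1+\varepsilon)}$ possibilities for $\operatorname{div}(\mathbf x)$.

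The remaining $n-3$ coordinates lie in $L(-\operatorname{div}(\mathbf x))$. Since $0\le m\le2g_K-2$, Clifford's theorem bounds the dimension of this space by $m/2+1$. The number of points in question is therefore
$$\ll\sum_{m'=0}^mq^{m'(3+\varepsilon)}q^{(m-m')(1+\varepsilon)}q^{(n-3)m/2}\ll q^{m((n+3)/2+\varepsilon)}.$$
By (13), this is within the stated error. ∎

*Proof of Corollary 1.* The set described is open, and it is non-empty because $d\le\binom{n-1+j}j$. By Lemma 7, we again need only bound the contribution of the fields with $m\le2g_K-2$.

Let $\mathbf x\in K^n$ represent a point counted, and put $\mathfrak B=-\operatorname{div}(\mathbf x)$. The independence condition says that the monomials of degree $j$ in $\mathbf x$ span $K$ over $k$. So $L(j\mathfrak B)$ contains a basis $\theta_1,\dots,\theta_d$ of $K/k$, and
$$\bigoplus_i\theta_iL(l\mathfrak A_0)\subseteq L\big(j\mathfrak B+(l\mathfrak A_0)_K\big)$$
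for every $l$. Comparing dimensions for large $l$ gives $d(l+1-g_k)\le jm+dl+1-g_K$, whence $g_K\le jm+dg_k$.

By Corollary 2 and (3), the contribution is $\ll q^{m(2j+(n+1)/2+\eta)}$ for every $\eta>0$. Since $n\ge4j+2$, we have $2j+(n+1)/2\le n-1/2$, and we may take $\eta=1/6$.

Finally, if $j=\lceil\log_5d\rceil$ and $n\ge4j+2$, then $\binom{n-1+j}j\ge\binom{5j}j\ge5^j\ge d$. ∎

## References

[BBCL] N. Bag, S. Baier, S. Chakraborty and S. Lynch, *The large sieve with polynomial moduli over $\mathbb F_q[t]$: a criterion for Zhao's conjecture*, arXiv:2612.04734.

[BCPZZ] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng, *Algorithmic list decoding of Reed–Solomon codes up to capacity*, arXiv:2609.08005.

[BP] E. Bombieri and J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).

[BS] A. Behajaina and S. Shankar, *Counting integral points of fixed degree and given height over function fields*, arXiv:2611.19949.

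[BT] V. Batyrev and Yu. Tschinkel, *Tamagawa numbers of polarized algebraic varieties*, Astérisque 251 (1998).

[CZ] P. Corvaja and U. Zannier, *On a general Thue's equation*, Amer. J. Math. 126 (2004).

[D] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, Pure Appl. Math. Q. 7 (2011).

[G] X. Gao, *On Northcott's theorem*, thesis, University of Colorado, 1995.

[GG] M. Green and P. Griffiths, *Two applications of algebraic geometry to entire holomorphic mappings*, The Chern Symposium 1979, Springer, 1980.

[GS] P. Gille and T. Szamuely, *Central simple algebras and Galois cohomology*, Cambridge University Press, 2006.

[HB] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).

[KT] D. Kettlestrings and J. L. Thunder, *Counting points of given height that generate a quadratic extension of a function field*, Int. J. Number Theory 11 (2015).

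[LL] A. Landesman and I. Levy, *The stable homology of Hurwitz modules and applications*, arXiv:2510.02068.

[M] A. Mânzăţeanu, *Counting points on $\mathrm{Hilb}^m\mathbb P^2$ over function fields*, arXiv:1905.04772.

[Mu] D. Mumford, *Rational equivalence of 0-cycles on surfaces*, J. Math. Kyoto Univ. 9 (1969).

[Schm] W. M. Schmidt, *Northcott's theorem on heights II. The quadratic case*, Acta Arith. 70 (1995).

[TW] J. L. Thunder and M. Widmer, *Counting points of fixed degree and given height over function fields*, Bull. London Math. Soc. 45 (2013). Our numbering follows the arXiv version of June 2011.

[W] M. Widmer, *Counting points of fixed degree and bounded height*, Acta Arith. 140 (2009).

[Y] T. Yasuda, *Manin's conjecture vs. Malle's conjecture*, arXiv:1505.04555.
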